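\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\al}{\alpha}\newcommand{\be}{\beta}\newcommand{\ga}{\gamma}
\newcommand{\del}{\delta}\newcommand{\eps}{\epsilon}\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}\newcommand{\Lam}{\Lambda}
\newcommand{\bR}{\mathbb R}\newcommand{\bZ}{\mathbb Z}\newcommand{\bE}{\mathbb E}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}\newcommand{\cH}{\mathcal H}\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}\newcommand{\cS}{\mathcal S}
\newcommand{\idist}[1]{\langle#1\rangle}

\begin{document}
\title[Counting solutions to Cassels' problem]{Counting solutions to Cassels' problem uniformly in the shifts}
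\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Shapira proved that for almost every pair $\al,\be$ the products $|n|\idist{n\al-\ga}\idist{n\be-\del}$ become arbitrarily small, whatever the shifts $\ga,\del$. We determine how often this happens. For almost every pair and every $0<\eps\le1$, the number of $1\le n\le N$ for which the product is at most $\eps$ equals $(2\eps+o(1))\log^2N$, uniformly in both shifts. The asymptotic lower bound persists when $\eps$ shrinks with $N$, provided $\eps\log N\to\infty$, and this range is optimal. In particular, Shapira's theorem holds with the rate $C/\log n$.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Notation}
We write $\om=(\al,\be)$ for a pair of real numbers and $\eta=(\ga,\del)$ for a \emph{shift}. Both matter only modulo $\bZ^2$. With $\idist{\cdot}$ the distance to $\bZ$, put
$$\cN(\om,\eta;N,\eps)=\#\{1\le n\le N:\ n\idist{n\al-\ga}\idist{n\be-\del}\le\eps\}.$$
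For $\psi\le1/4$, the condition $\idist\ga\idist\del\le\psi$ defines a set of measure $4\psi(1+\log(1/4\psi))$. Hence for every $\om$, and for $(\log N)^{-3/2}\le\eps\le1$,
\begin{equation}\label{mean}
\int_{[0,1]^2}\cN(\om,\eta;N,\eps)\,d\eta=(1+o(1))\,2\eps\log^2N .
\end{equation}

\subsection{Cassels' problem}
By a theorem of Khintchine, every $\al$ admits a $\ga$ with $\inf_{n\ge1}n\idist{n\al-\ga}>0$. Cassels \cite[p.~307]{Ca} asked what happens for products of more linear forms. Shapira \cite{Sh} settled this by showing that almost every $\om$ satisfies
\begin{equation}\label{shapira}
\liminf_{|n|\to\infty}|n|\idist{n\al-\ga}\idist{n\be-\del}=0\qquad\text{for all }\ga,\del .
\end{equation}
Gorodnik and Vishe \cite{GV} inserted into \eqref{shapira} a small power of the fifth iterated logarithm of $|n|$. The problem of the true rate is raised in \cite[\S6.4.2]{BRV}.

More is known when the exceptional set of pairs may depend on a shift. If $\ga$ is fixed and only $\del$ is arbitrary, the rate $C/\log n$ was obtained by Hauke, Shubin, Stefanescu and Zafeiropoulos \cite{HSSZ}, after work of Chow and Technau \cite{CT2} and others. Solutions were counted by Wang and Yu \cite{WY} for $\eta=0$, and lower bounds for other fixed shifts are in \cite{CT1}.

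\subsection{Counting solutions}
Our main result says that no shift has appreciably fewer solutions than the average \eqref{mean}.

\begin{theorem}\label{main}
For every $\rho>0$ there is $K>0$ such that the following holds for almost every $\om$. For all $N\ge N_0(\om,\rho)$, all shifts $\eta$ and all $K/\log N\le\eps\le1$,
$$\cN(\om,\eta;N,\eps)\ge(1-\rho)\,2\eps\log^2N .$$
\end{theorem}

In view of \eqref{mean}, $\min_\eta\cN\sim2\eps\log^2N$ whenever $\eps\log N\to\infty$. Taking $\rho=1/2$ and $\eps=K/\log N$ gives a rate in \eqref{shapira}.

\begin{corollary}\label{rate}
There is an absolute constant $C$ such that almost every $\om$ satisfies
$$\liminf_{n\to\infty}n\log n\,\idist{n\al-\ga}\idist{n\be-\del}\le C\qquad\text{for all }\ga,\del .$$
\end{corollary}

For fixed $\eps$, no shift has appreciably more solutions either.

\begin{theorem}\label{asymptotic}
For almost every $\om$ and every $0<\eps\le1$,
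$$\lim_{N\to\infty}\ \sup_\eta\left|\frac{\cN(\om,\eta;N,\eps)}{\log^2N}-2\eps\right|=0 .$$
\end{theorem}

Finally, the condition $\eps\log N\to\infty$ cannot be relaxed.

\begin{theorem}\label{sharp}
For every $K>0$ there is $\rho>0$ such that for almost every $\om$ there are infinitely many $N$ with
$$\min_\eta\cN(\om,\eta;N,\eps)\le(1-\rho)\,2\eps\log^2N,\qquad\eps=K/\log N .$$
\end{theorem}

Theorems \ref{main} and \ref{asymptotic} are proved in \S\ref{counting}, and Theorem \ref{sharp} in \S\ref{few}.

\subsection{Remarks}
\begin{enumerate}
\item In \cite{Sh}, \eqref{shapira} is deduced from the density of the set of products. Theorem \ref{asymptotic} shows that the products falling in $[0,1]$ are equidistributed there, for every shift.
\item One would like the two-sided formula in the whole range $\eps\log N\to\infty$. We prove the upper bound only for fixed $\eps$. We also do not determine the best constant in Corollary \ref{rate}.
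\item The proof has two stages. For a single shift, a shortage of solutions has exponentially small probability (\S\ref{product}, \S\ref{single}). The exponent is too small for a union bound over all shifts. In \S\ref{all} we show that the shifts which could be short of solutions everywhere lie in a list small enough for the union bound.
\item The use of entropy in \S\ref{single} is related to the product structure of conditional measures in \cite{EKL} and to the entropy decrement argument of \cite{Ta}. Lemma \ref{sieve} is in the spirit of the Fourier proofs of projection theorems by Kaufman and Falconer. No rigidity theorem is used.
\end{enumerate}

\section{Basic notions: grids, boxes and frequencies}

Throughout, $T$ is a large power of two, $e(u)=e^{2\pi iu}$, and $|E|$ is the Lebesgue measure of a set $E$. Boxes and rectangles are parallel to the axes. A dyadic interval has \emph{level} $a$ if its length is $2^{-a}$. Vectors in $\bR^3$ are written $(v_0,v_1,v_2)$ and measured in the maximum norm.

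Consider the grid
$$y(\om,\eta)=\{(n,\ n\al-\ga-p_1,\ n\be-\del-p_2):n,p_1,p_2\in\bZ\},$$
the lattice $x(\om)=y(\om,0)$, and the matrices $g_{s,t}=\mathrm{diag}(2^{-s-t},2^s,2^t)$. A pair $(s,t)$ of nonnegative integers is called a \emph{cell}. For a box $B$ and a function $f$ put
$$N_B(\om,\eta)=\#(y(\om,\eta)\cap B),\qquad F_{s,t}(\om,\eta)=\sum_{v\in y(\om,\eta)}f(g_{s,t}v).$$
The lattice dual to $g_{s,t}x(\om)$ consists of the vectors
\begin{equation}\label{dual}
\bigl(2^{s+t}(h_0-h\cdot\om),\ 2^{-s}h_1,\ 2^{-t}h_2\bigr),\qquad h_0\in\bZ,\ h=(h_1,h_2)\in\bZ^2 .
\end{equation}
Write $\bar h_i=\max(1,|h_i|)$. Let $\Om_T$ be the set of $\om\in[0,1)^2$ such that
\begin{equation}\label{D}
\bar h_1\bar h_2\idist{h\cdot\om}\ge T^{-3}\qquad\text{for }0<|h|\le2^{10T}.
\end{equation}
Summing over $h$ shows that its complement has measure $O(1/T)$.

\begin{lemma}\label{fourier}
Let $B$ be a box with sides $L_0,L_1,L_2$, let $1\le M<L_0/2$, and let $\nu$ be a measure on $\bR^2/\bZ^2$ of finite mass $\|\nu\|$. Then
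$$\Bigl|\int N_B(\om,\eta)\,d\nu(\eta)-|B|\,\|\nu\|\Bigr|\ll|B|\Bigl(\frac{\|\nu\|}M+\sum_h|\hat\nu(h)|\Bigr),$$
where the sum is over $h\ne0$ with $|h_i|\le M/L_i$ for $i=1,2$ and $\idist{h\cdot\om}\le M/L_0$.
\end{lemma}

\begin{proof}
Let $m_i^\pm$ be Selberg's majorant and minorant of the $i$-th side \cite[Ch.~1]{Mo}. Their Fourier transforms vanish outside $[-M/L_i,M/L_i]$, and their $L^1$ error is $L_i/M$. Put $f^+=\prod m_i^+$ and $f^-=f^+-\sum_i(m_i^+-m_i^-)\prod_{j\ne i}m_j^+$. Then $f^-\le1_B\le f^+$ and $\|f^\pm-1_B\|_1\ll|B|/M$. By Poisson summation,
$$\sum_{v\in y(\om,\eta)}f^\pm(v)=\sum_{h_0,h}\widehat{f^\pm}(h_0-h\cdot\om,h)\,e(-h\cdot\eta).$$
Integrate this against $\nu$.
\end{proof}

Take $M=T^{1/4}$ and a point mass. By \eqref{D}, for $\om\in\Om_T$ and every $\eta$,
\begin{equation}\label{bigbox}
N_B(\om,\eta)\asymp|B|\qquad\text{if }|B|\ge T^4\text{ and }2^{-5T}\le L_1,L_2\le1 .
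\end{equation}

\begin{lemma}\label{sieve}
Let $s,t\le2T$, $1\le W\le s$ and $T\le Z\le2^T$. Fix $\be$ and a dyadic interval $J$ of level $2s+t-W$. Let $I$ range over the subintervals of $J$ of level $2s+t$ for which $I\times\{\be\}$ meets $\Om_T$. Let $\cH_I$ be the set of $h\ne0$ with
$$|h_1|\le Z2^s,\qquad|h_2|\le Z2^t,\qquad\idist{h\cdot\om}\le Z2^{-s-t}\ \text{ for some }\al\in I .$$
Let $\nu$ be a measure of mass at most $1$ on an interval of length $2^{W-s}$, giving mass at most $m$ to every interval of length $2^{-s}$. Then
$$2^{-W}\sum_I\sum_{h\in\cH_I}|\hat\nu(h_1)|\ll Z^{10}\sqrt m .$$
\end{lemma}

\begin{proof}
Choose $\om_I\in\Om_T\cap(I\times\{\be\})$. For $h\in\cH_I$ we have $\idist{h\cdot\om_I}\le2Z2^{-s-t}$. By \eqref{D} applied to differences, the numbers $h\cdot\om_I$ are $\gg Z^{-5}2^{-s-t}$ apart modulo one. So $\#\cH_I\ll Z^6$. Since $\|\nu\|\le(2^Wm)^{1/2}$, this proves the lemma if $2^s\le Z^6$.

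Otherwise \eqref{D} gives $|h_1|\gg2^sZ^{-5}$, so each $h$ belongs to $O(Z^7)$ of the sets $\cH_I$. Cut the range of $h_1$ into bins of length $2^{s-W}$, and fix one of the points $\om_I$, say $\om_0$. Every $h\in\bigcup\cH_I$ has $\idist{h\cdot\om_0}\ll Z2^{W-s-t}$. Within one bin these numbers are $\gg Z^{-4}2^{W-s-t}$ apart. So each bin contains $O(Z^5)$ vectors $h$.

Let $\phi$ be the convolution of $\nu$ with the uniform density on an interval of length $2^{-s}/10Z$. Then $|\hat\nu|\le2|\hat\phi|$ on $[-Z2^s,Z2^s]$ and $\|\phi\|_2^2\ll Z2^sm$. Also $\phi$ lives on an interval of length $2^{W-s+1}$. The large sieve inequality gives
$$\sum_{\rm bins}\max|\hat\phi|^2\ll2^{W-s}\|\phi\|_2^2\ll Z2^Wm .$$
Hence $2^{-W}\sum_I\sum_h|\hat\nu(h_1)|^2\ll Z^{13}m$. Now apply Cauchy--Schwarz.
\end{proof}

\section{Equidistribution over product sets}\label{product}

The next estimate holds for every shift, and the weights in it are arbitrary.

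\begin{proposition}\label{bilinear}
There is an absolute constant $A$ with the following property. Put $L=\lceil A\log_2T\rceil$. Let $f$ be smooth and supported in $\{v_0\ge T^{-10},\ |v|\le T^{10}\}$, with $\partial^{\mathbf k}f\ll_{\mathbf k}T^{10|\mathbf k|}$ for all $\mathbf k$. Let $\sqrt T\le s,t\le T$, and let $D$ be a rectangle with sides $2^{L-2s-t}$, $2^{L-s-2t}$ which meets $\Om_T$. Then for every $\eta$ and all measurable $\psi_1,\psi_2$ bounded by $1$,
$$\frac1{|D|}\int_D\psi_1(\al)\psi_2(\be)\Bigl(F_{s,t}(\om,\eta)-\int f\Bigr)d\om\ll T^{-10}.$$
\end{proposition}

\begin{proof}
Let $\kappa>0$ be a small absolute constant. Put $A=10\kappa^{-2}$, $R=2^L$ and $Z=R^\kappa$. We write $\lesssim$ for inequalities valid up to a factor $R^{O(\kappa^2)}$. The transform $\hat f$ and its gradient are $\lesssim1$, and $\hat f$ decays rapidly beyond $T^{10}$. We may therefore discard its values at arguments larger than $R^{2\kappa^2}$, and we do so without comment.

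Choose $\om_0\in D\cap\Om_T$ and write $g_{s,t}y(\om_0,\eta)=\Lam+w$ with $\Lam$ a lattice. By \eqref{dual}, \eqref{D} and $s,t\ge\sqrt T$,
\begin{equation}\label{norm}
|\xi_0\xi_1\xi_2|\ge T^{-3}\qquad\text{for }\xi\in\Lam^*,\ 0<|\xi|\le R^{10}.
\end{equation}
Hence a box of volume $V$ with sides at most $R^9$ contains $\lesssim1+V$ points of $\Lam^*$.

Write $\om=\om_0+(2^{-2s-t}X,2^{-s-2t}Y)$, so that $X$ and $Y$ range over intervals of length $R$. By Poisson summation, the quantity to be estimated is $\sum_{\xi\in\Lam^*}a(\xi)$, where $a(0)=0$ and otherwise
$$a(\xi)=\frac{e(\xi\cdot w)}{R^2}\iint\psi_1(X)\psi_2(Y)\,\hat f(\xi_0-\xi_1X-\xi_2Y,\ \xi_1,\ \xi_2)\,dX\,dY .$$
By Minkowski's theorem there is a nonzero $k\in\Lam^*$ with $|k_0|\le R^{2/3}$ and $|k_1|,|k_2|\le R^{-1/3}$. By \eqref{norm}, $|k_1|,|k_2|\gtrsim R^{-1/3}$. Let $d(\xi)$ be the distance from $(\xi_1,\xi_2)$ to the union of the four lines $\xi_1=0$, $\xi_2=0$, $\xi_1/k_1=\pm\xi_2/k_2$.

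\smallskip\noindent\textbf{Claim 1.} \emph{The sum of $|a(\xi)|$ over $d(\xi)\le2/Z$ is $\lesssim1/Z$.}

Consider the $\xi$ with $\max(|\xi_1|,|\xi_2|)\asymp\sigma$, where $\sigma\lesssim1$ is dyadic. Only those with $|\xi_0|\lesssim1+R\sigma$ matter, so $\sigma\gtrsim R^{-1/3}$ by \eqref{norm}. For them $|a(\xi)|\lesssim1/(R\sigma)$. If $\sigma\le1/Z$, there are $\lesssim R\sigma^3$ such vectors. If $\sigma>1/Z$, cover the relevant part of the plane by $O(\sigma Z)$ squares of side $1/Z$, which gives $\lesssim R\sigma^2/Z$ vectors. Summing over $\sigma$ proves the claim.

\smallskip\noindent\textbf{Claim 2.} \emph{Let $J=\lfloor R^{3/10}\rfloor$. If $d(\xi)>1/Z$, $|\xi_0|\lesssim R$ and $|\xi_1|,|\xi_2|\lesssim1$, then $|J^{-1}\sum_{j=1}^Ja(\xi+jk)|\lesssim1/(RZ)$.}

Put $\xi^j=\xi+jk$. Then $\xi_i^j=\xi_i+O(R^{-1/30})$ for $i=1,2$. The lines $\xi_0^j=\xi_1^jX+\xi_2^jY$ pass through a common point. As $|\xi_1k_2-\xi_2k_1|\gtrsim R^{-1/3}/Z$, this point has size $\lesssim RZ$. Move the origin there, so that the first argument of $\hat f$ becomes $-(\xi_1^jX+\xi_2^jY)$. For each $j$ and $X$, only an interval of $Y$ of length $\lesssim Z$ matters. So the range $|X|\le RZ^{-2}$ contributes $\lesssim1/(RZ)$.

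Cut the remaining range into $Z^{O(1)}$ intervals, on each of which $X=X_0(1+O(Z^{-2}))$ for a constant $X_0$. On such an interval only one sign of $Y$ matters, and we restrict to it. Put $G(j)=\log|\xi_1^j/\xi_2^j|$. Wherever either of the two quantities
$$\xi_1^jX+\xi_2^jY,\qquad u=\xi_1X_0\bigl(\log|X|-\log|Y|+G(j)\bigr)$$
is $\lesssim1$, they differ by $\lesssim Z^{-2}$. We may therefore replace the factor $\hat f(\cdots)$ by $\hat f(-u,\xi_1,\xi_2)$, at a total cost $\lesssim1/(RZ)$.

Write $\hat f(-u,\xi_1,\xi_2)=\int\phi(n)e(nu)\,dn$, where $\phi\lesssim1$ is supported in $[T^{-10},T^{10}]$. With $\tau=n\xi_1X_0$, one interval contributes at most
\begin{equation}\label{mellin}
R^{-2}\int|\phi(n)\Psi_1(\tau)\Psi_2(-\tau)|\,\Bigl|\frac1J\sum_{j=1}^Je\bigl(jk\cdot w+\tau G(j)\bigr)\Bigr|\,dn .
\end{equation}
Here $\Psi_i(\tau)=\int\psi_i(X)e(\tau\log|X|)\,dX$, taken over the relevant range. By Plancherel's theorem in the variable $\log|X|$, we have $\|\Psi_i\|_2^2\le R^2Z^{O(1)}$. Also $|\xi_1X_0|$ and $|\tau|$ are of size $RZ^{O(1)}$, where the exponent may have either sign.

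We have $G^{(4)}(j)=-6\bigl((k_1/\xi_1^j)^4-(k_2/\xi_2^j)^4\bigr)$. Since $d(\xi)>1/Z$, this gives $|\tau G^{(4)}|=R^{-1/3}Z^{O(1)}$ on $[0,J]$. Van der Corput's estimate \cite[Theorem 5.13]{Ti} says that if $\lambda\le|\varphi^{(4)}|\le H\lambda$ on $[0,J]$, then
$$\sum_{j=1}^Je(\varphi(j))\ll H^{1/4}J\lambda^{1/14}+J^{3/4}\lambda^{-1/14}.$$
The shift enters only through the linear term $jk\cdot w$, which this estimate does not see. So the average over $j$ in \eqref{mellin} is at most $Z^{O(1)}R^{-1/42}$, and \eqref{mellin} is at most $Z^{O(1)}R^{-1-1/42}$. The claim follows for small $\kappa$.

\smallskip
Finally write $\sum_\xi a(\xi)=\sum_\xi J^{-1}\sum_ja(\xi+jk)$. Claim 1 handles the $\xi$ with $d(\xi)\le1/Z$. Of the others only $\lesssim R$ matter, and Claim 2 handles them. The total is $\lesssim1/Z$, which is $O(T^{-10})$ for small $\kappa$.
\end{proof}

\section{A single shift}\label{single}

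\subsection{Observables}
Let $\Sigma=\{(v_0,v_1):\frac12<v_0\le1,\ \frac12<|v_1|\le1\}$.

\begin{definition}
An \emph{observable} of mean $m$ and width $V$ is a family $\Phi_{s,t}(\om,\eta)$ built from a smooth $f:\bR^3\to[0,1]$, with $\partial^{\mathbf k}f\ll_{\mathbf k}T^{5|\mathbf k|}$, in one of the following ways.
\begin{enumerate}
\item[(a)] $T^{-1}\le V\le T^{-0.9}$, $f$ is supported in $\Sigma\times[-V,V]$, $\Phi=F$ and $m=\int f$.
\item[(b)] $V=T^{-0.9}$, $f$ is supported in $\Sigma\times[\tau,\tau+V]$ with $|\tau|\le5$, $\Phi=F$ and $m=\int f$.
\item[(c)] $V=1$, $f$ is supported in $[\frac14,2]\times[-5,5]^2$, $\Phi=\max(1-F,0)$ and $m=1-\int f\ge0$.
\end{enumerate}
A \emph{square} of side $W$ is a set $\cS=[s_0,s_0+W)\times[t_0,t_0+W)$ of cells inside $[\sqrt T,T]^2$. It is \emph{$\rho$-poor} at $(\om,\eta)$ if
$$\sum_{(s,t)\in\cS}\Phi_{s,t}(\om,\eta)\le(m-\rho V)W^2 .$$
\end{definition}

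In all cases $\Phi\ge0$ and $0\le m\le V$. Put $\ell=\lceil\log^2T\rceil$.

\begin{lemma}[Stability]\label{stable}
Let $\om\in\Om_T$ and $\sqrt T\le s,t\le T$. Each of the following moves changes $\Phi_{s,t}(\om,\eta)$ by at most $T^{-5}$:
\begin{enumerate}
\item moving $\al,\be,\ga,\del$ by at most $2^{-2s-t-\ell}$, $2^{-s-2t-\ell}$, $2^{-s-\ell}$, $2^{-t-\ell}$ respectively;
\item adding $k\om$ to $\eta$, where $k\in\bZ$ and $|k|\le2^{s+t-\ell}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{bigbox}, only $O(T^4)$ points of $g_{s,t}y(\om,\eta)$ are involved. Each moves by $O(2^{-\ell})$.
\end{proof}

Thus a $\rho$-poor square remains $\rho/2$-poor after boundedly many such moves.

\subsection{Multiplicities}
Put $r=\lfloor\frac1{200}\log_2T\rfloor$ in case (a) and $r=1$ otherwise. Let
$$F^*_{s,t}=\sum_{0\le i,j<r}F_{s-i,t-j},\qquad\cR'=\bigcup_{0\le i,j<r}g_{i,j}\bigl((0,1]\times[-1,1]\times[-V,V]\bigr),$$
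$$\cB=[-1,1]\times[-T^{0.01},T^{0.01}]\times[-T^{-0.89},T^{-0.89}].$$
Write $\Lam=g_{s,t}x(\om)$. Let $\cE_{s,t}(\om)$ be the sum of two counts. The first is the number of ordered pairs of linearly independent vectors in $\Lam\cap\cB$. The second is the number of pairs $(w,k)$ with $0\ne w\in\Lam$, $k\ge1$ an integer, $kw\in\cB$ and $|w_0|\le T^{-2}$.

\begin{lemma}\label{mult}
Let $\sqrt T\le s,t\le T$. Then $\int\cE_{s,t}\,d\om\ll T^{-1.7}$. In cases (a) and (b), for every integer $M\ge3$,
\begin{equation}\label{multbound}
F^*_{s,t}\le7M+7\cE_{s,t}+7\sum_{M\le k\le T^2}\#\{w\in\Lam:\ kw\in\cR',\ w_0>T^{-2}\}.
\end{equation}
\end{lemma}

\begin{proof}
Nonzero vectors of $\Lam\cap\cB$ have $w_0\ne0$. So the second count has mean $\ll\sum_kT^{-2}k^{-2}$. For the first, put $N_0=2^{s+t}$, $X=T^{0.01}2^{-s}$ and $Y=T^{-0.89}2^{-t}$, and let $1\le n\le n'\le N_0$. The $\al$ with $|n\al-p|,|n'\al-p'|\le X$ for some $p/n\ne p'/n'$ have measure $O(X^2)$. Those with $p/n=p'/n'$ have measure $O(X\gcd(n,n')/n')$. The same holds for $\be$ and $Y$. For independent vectors the fractions differ in at least one coordinate. Hence the mean is
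$$\ll(N_0XY)^2+XY(X+Y)N_0\log N_0\ll T^{-1.7}.$$

The sets $g_{i,j}\operatorname{supp}f$ are disjoint. So $F^*_{s,t}$ is at most the number $n$ of points of $g_{s,t}y(\om,\eta)$ in their union. Assume $n>21$. The differences of these points lie in $\Lam\cap\cB$. If the points are not collinear, then $n\le\cE_{s,t}+1$.

Otherwise they lie in $v+\bZ w$ for some $w\in\Lam$ with $w_0>0$. It suffices to show that $kw\in\cR'$ for $1\le k\le n/7$. In case (b) this follows from the difference of the two extreme points. In case (a), for each $i$ at most $2n/7+1$ of the points have $|v_i|<n|w_i|/7$. So one of them has $|v_i|\ge n|w_i|/7$ for all $i$, and the box of $\cR'$ containing it contains $kw$.
\end{proof}

Let $L$ be as in Proposition \ref{bilinear}. Let $\bar\cE_{s,t}(\om)$ be the average of $\cE_{s,t}$ over the dyadic rectangle of levels $(2s+t-L,\,s+2t-L)$ containing $\om$. Put
$$\Om_T'=\Bigl\{\om\in\Om_T:\sum_{\sqrt T\le s,t\le T}\bar\cE_{s,t}(\om)\le T^{1/2}\Bigr\}.$$
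Its complement has measure $O(T^{-1/5})$. As $T$ runs over powers of two, almost every $\om$ lies in $\Om_T'$ for all large $T$.

\subsection{A large deviation bound}

\begin{proposition}\label{fixed}
For every $\rho>0$ there is $c>0$ such that the following holds for large $T$. Take an observable of width $V$, and a square $\cS$ with corner $(s_0,t_0)$ and side $W\ge\max(T/\log T,1/V)$. Let $D\subset[0,1)^2$ be a dyadic rectangle of levels at most $(2s_0+t_0-L,\,s_0+2t_0-L)$. Then for every $\eta$,
$$|\{\om\in D\cap\Om_T':\ \cS\text{ is $\rho$-poor at }(\om,\eta)\}|\le2^{-cW}|D| .$$
\end{proposition}

\begin{proof}
Suppose not, and let $Q$ be normalized Lebesgue measure on this set. Let $\cF_{a,b}$ be generated by the first $a$ binary digits of $\al$ and the first $b$ of $\be$. Let $H(a,b)$ be the relative entropy of $Q$ on $\cF_{a,b}$ with respect to the uniform measure on $D$. Then $0\le H\le cW$ and $H$ increases in each variable. Its mixed second differences are conditional mutual informations, hence nonnegative.

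Let $z=(s,t)$ range over the cells with $(s-i,t-j)\in\cS$ for all $0\le i,j<r$. Put $(a,b)=(2s+t-L,\,s+2t-L)$. Define a measure $\pi_z$ as follows. It agrees with $Q$ on $\cF_{a,b}$. Given $\cF_{a,b}$, the next $5L$ digits of $\al$ and the next $5L$ digits of $\be$ are independent, each with its conditional law under $Q$. Later digits are uniform. On each atom of $\cF_{a,b}$ of positive mass, $\pi_z$ thus has a conditional density $\psi_1(\al)\psi_2(\be)$. Every such atom meets $\Om_T$.

Let $I_z$ be the relative entropy of $Q$ with respect to $\pi_z$ on $\cF_{a+5L,b+5L}$. It is the mixed difference of $H$ over a $5L\times5L$ block, so
\begin{equation}\label{info}
\sum_zI_z\ll cL^2W .
\end{equation}
Call a point \emph{light} if $\psi_1,\psi_2\le T^{0.01}$ there. Let $q_z$ be the $\pi_z$-measure of the other points. We have $\bE_{\pi_z}\log^+\psi_1\le H(a+5L,b)-H(a,b)+1$, and likewise for $\psi_2$. Telescoping and Markov's inequality give
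\begin{equation}\label{heavy}
\sum_zq_z\ll(c+o(1))W^2 .
\end{equation}

Fix a large integer $M$. Put $G_z=\min(F_z^*,7M)$ in cases (a), (b), and $G_z=\Phi_z$ in case (c). The light points form a product set in each atom, so Proposition \ref{bilinear} applies to them. In cases (a), (b) apply it to $F_z^*$, and also, with $\eta=0$, to smooth majorants of the boxes in \eqref{multbound}. These have total integral $O(r^2V/M^2)$. In case (c) use $\Phi_z\ge1-F_z$. In all cases we obtain
$$\bE_{\pi_z}G_z\ge r^2\bigl(m-Vq_z-O(V/M^2)\bigr)-O\bigl(T^{0.02}\,\bE_Q\bar\cE_z+T^{-5}\bigr).$$

By \eqref{bigbox}, only $O(2^{2L})$ grid points affect $G_z$ on one of our atoms. So $G_z$ varies by $O(T^{11}2^{2L-4L})=O(T^{-5})$ on atoms of $\cF_{a+5L,b+5L}$. Apply the inequality $\bE_Q\varphi\le I_z+\log\bE_{\pi_z}e^\varphi$ to the discretization of $\varphi=-G_z/M^2$. Since $0\le G_z\le7M$, this gives
$$\bE_QG_z\ge(1-7/M)\,\bE_{\pi_z}G_z-M^2I_z-O(T^{-5}).$$
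Now sum over $z$ and divide by $r^2$. Using \eqref{info}, \eqref{heavy} and the definition of $\Om_T'$,
$$\bE_Q\sum_{\cS}\Phi_{s,t}\ge\bigl(m-O(c+1/M)V-o(V)\bigr)W^2-O\bigl(cM^2L^2W/r^2\bigr).$$
In case (a) we have $L\ll r$, so the last term is $O(cM^2VW^2)$. In the other cases it is $o(VW^2)$. Choose $M$ large and then $c$ small. The right side then exceeds $(m-\rho V)W^2$, contrary to the definition of $Q$.
\end{proof}

\section{From one shift to all shifts}\label{all}

\begin{proposition}\label{amplify}
For every $\rho>0$ there are an integer $q\ge2$ and $c'>0$ such that the following holds for large $T$. Take an observable of width $V$, and a square divided into $q^2$ subsquares of side $w\ge\max(T/\log T,1/V)$. Then the set of $\om\in\Om_T'$ for which some shift makes all the subsquares $\rho$-poor has measure at most $2^{-c'w}$.
\end{proposition}

\begin{proof}
Let $c$ be given by Proposition \ref{fixed} for $\rho/8$, decreased so that $1/c$ is an integer. Put
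$$\theta=c/100,\quad q_1=200/\theta,\quad k=4q_1/c,\quad J=8k^2,\quad q=Jq_1/\theta .$$
Let $W=qw$ and $W_1=q_1w$, and let $(s_0,t_0)$ be the corner of the square.

Let $\Om''$ be the set of $\om\in\Om_T'$ such that, for each subsquare, the shifts making it $\rho/8$-poor have measure at most $2^{-cw/2}$. Proposition \ref{fixed} and Fubini's theorem give $|\Om_T'\setminus\Om''|\le q^22^{-cw/2}$.

Fix $S\in s_0+W_1\bZ$ with $s_0<S\le s_0+W$. For $1\le j\le J$ put $t_j=t_0+jW_1\le t_0+\theta W$, and consider the subsquares
$$\cS_j=[S-2w,S-w)\times[t_j-2w,t_j-w).$$
Let $E_j(\om,\rho')$ be the set of shifts making $\cS_j$ $\rho'$-poor. Let $U=2^{-S}\{0,1,\dots,2^{W_1}-1\}$.

\smallskip\noindent\textbf{Claim 1.} \emph{For $\om\in\Om''$ outside a set of measure $2^{-w}$, and for every $\eta$, at most $2^{\theta W_1}$ elements $u\in U$ satisfy $\eta+(u,0)\in\bigcap_jE_j(\om,\rho/2)$.}

Fix $\be$. For each dyadic interval $I$ of level $2S+t_j$ such that $I\times\{\be\}$ meets $\Om''$, choose a point $\om_I$ of the intersection. Let $B$ be the box centred at $0$ with half-sides $2^{S+t_j-5w}$, $2^{-S}$, $2^{-t_j}$, and put $O=\{\eta:N_B(\om_I,\eta)\ge1\}$. Translation by an element of $O$ consists of two moves allowed by Lemma \ref{stable} on $\cS_j$. By \eqref{bigbox}, the torus is covered by at most $2^{6w}$ translates $\eta_*+O$. Let $\cA_j$ be the family of the corresponding sets
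$$\{u\in U:\ \eta_*+(u,0)\in E_j(\om_I,\rho/4)\}.$$
It depends on $\al$ only through the interval $I\ni\al$. By stability, for every $\eta$ the set $\{u:\eta+(u,0)\in E_j(\om,\rho/2)\}$ lies in a member of $\cA_j$.

For nonempty $A\subset U$ let $\nu_A$ be the uniform probability measure on $A$. Say that $j$ is \emph{good} for $A$ if $\sum_{h\in\cH_I}|\hat\nu_A(h_1)|\le1$. Here $\cH_I$ is as in Lemma \ref{sieve}, with $(s,t)=(S,t_j)$ and $Z=2^{5w}$. If $j$ is good for $A$, then
\begin{equation}\label{shrink}
\#(A\cap A')\le2^{-cw/4}\,\#A\qquad\text{for all }A'\in\cA_j .
\end{equation}
Indeed, for $\eta\in E_j(\om_I,\rho/4)$ stability gives
$$\int_{E_j(\om_I,\rho/8)}N_B(\om_I,\eta-\eta')\,d\eta'=\int N_B(\om_I,\eta')\,d\eta'\gg|B| .$$
Put $\eta=\eta_*+(u,0)$ and integrate the left side against $\nu_A$. By Lemma \ref{fourier} with $M=1$, the result is $\ll2^{-cw/2}|B|$. This proves \eqref{shrink}.

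Call $A$ \emph{large} if $\#A>2^{\theta W_1}=2^{200w}$. Fix a large $A$ and the first $2S+t_j-W_1$ digits of $\al$. By Lemma \ref{sieve}, the conditional probability that $\om_I$ exists and $j$ is not good for $A$ is $O(2^{50w-100w})$, hence at most $2^{-w}$. This event is determined by the first $2S+t_j$ digits, and $t_{j+1}=t_j+W_1$. So these bounds multiply over successive $j$.

Split $\{1,\dots,J\}$ into $k$ runs of length $8k$. At the start of a run, consider all intersections of at most $k$ members of the earlier families $\cA_j$, including $U$ itself. There are at most $2^{7kw}$ of them, and they are determined by the digits already revealed. So outside a set of $\al$ of measure $k2^{-kw}\le2^{-w}$, every run contains a good index for each such intersection that is large.

Now let $\eta$ be arbitrary and start from $A=U$. As long as $A$ is large, choose a good $j$ in the next run, and intersect $A$ with the member of $\cA_j$ attached to $\eta$. Since $kcw/4=W_1$, \eqref{shrink} shows that $A$ ceases to be large within $k$ runs. It contains all the $u$ in question, so the claim follows.

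\smallskip
The same claim holds with the two coordinates exchanged. Let $\Om'''\subset\Om''$ be the set where both versions hold for every $S$. Let $D$ be a dyadic rectangle of levels $(2s_0+t_0+2.2W,\ s_0+2t_0+2.2W)$. Let $\cS'$ be the square with corner $(s_0+0.8W,\,t_0+0.8W)$ and side $W/10$. It is a union of subsquares.

\smallskip\noindent\textbf{Claim 2.} \emph{There is a list of at most $2^{5\theta W}$ shifts, depending only on $D$, with the following property. If $\om\in D\cap\Om'''$ and some shift makes all subsquares $\rho$-poor, then a shift in the list makes $\cS'$ $\rho/2$-poor.}

Fix $\om_D\in D\cap\Om'''$, and let $\om,\eta$ be as in the claim. By \eqref{bigbox}, we can add to $\eta$ a multiple $n\om$ with $|n|\le2^{s_0+t_0-\ell}$ to arrange that $0\le\ga<2^{\ell-s_0}$ and $0\le\del<2^{\ell-t_0}$. The list consists of the truncations of all shifts obtained in this way to the levels $(s_0+W,\,t_0+W)$. It has the stated property by Lemma \ref{stable}.

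It remains to count it. The digits up to the levels $(s_0+\theta W,\,t_0+\theta W)$ can be chosen in $2^{2\theta W+2\ell}$ ways. For each $S$, truncate $\ga$ at level $S$ and $\del$ at level $t_0+\theta W$. By Lemma \ref{stable}, the result lies in $\bigcap_jE_j(\om_D,\rho/2)$. By Claim 1, once the earlier digits are known, the digits of $\ga$ between the levels $S-W_1$ and $S$ can be chosen in at most $2^{\theta W_1}$ ways. So the remaining digits of $\ga$ contribute a factor at most $2^{\theta W}$. The same holds for $\del$, and the claim follows.

\smallskip
Apply Proposition \ref{fixed} to $\cS'$, $D$ and each shift in the list. The $\om$ of Claim 2 have relative measure at most $2^{5\theta W-cW/10}=2^{-cW/20}$ in $D$. Summing over $D$ finishes the proof.
\end{proof}

Let $\Delta_n$ be the set of cells with $s,t\ge\sqrt T$ and $s+t\le n$.

\begin{corollary}\label{triangle}
For every small $\rho>0$ there is $K$ with the following property. For each $T$, fix at most $T^{10}$ observables of width at least $K/T$. Then for almost every $\om$ and all large $T$, each of them satisfies
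$$\sum_{\Delta_n}\Phi_{s,t}(\om,\eta)\ge\bigl(m-O(\rho V)\bigr)\frac{n^2}2\qquad\text{for all }\eta\text{ and all }T/2\le n\le T .$$
The implied constant is absolute.
\end{corollary}

\begin{proof}
Take $q$ from Proposition \ref{amplify}, and $d$ with $(1-q^{-2})^d\le\rho$. Put $w=\lfloor\rho T/q^d\rfloor$ and $K=2q^d/\rho$, so that $Vw\ge1$. By the Borel--Cantelli lemma, for almost every $\om$ and large $T$ the following holds for all our observables and all $\eta$. Every square of side $q^iw$, $1\le i\le d$, has a subsquare which is not $\rho$-poor.

Cover all but $O(\rho T^2)$ cells of $\Delta_n$ by disjoint squares of side $q^dw$ lying in it. In each, set aside one subsquare which is not $\rho$-poor, and repeat inside the other subsquares. After $d$ rounds, the squares set aside cover all but $O(\rho T^2)$ cells. As $\Phi\ge0$ and $m\le V$, the result follows.
\end{proof}

\section{The number of solutions}\label{counting}

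Given $N$, put $n=\log_2N$ and choose $T$ with $T/2<n\le T$. The region
$$\cR_\eps=\{v\in\Sigma\times\bR:\ |v_0v_1v_2|\le\eps\}$$
lies in $\Sigma\times[-4\eps,4\eps]$ and has volume $4\eps\log^22$. Thus $|\cR_\eps|\,n^2/2=2\eps\log^2N$.

\begin{proof}[Proof of Theorem \ref{main}]
By monotonicity we may assume $\eps\in T^{-2}\bZ$. If $4\eps\le T^{-0.9}$, put $V=4\eps$ and treat $\cR_\eps$ as a single piece. Otherwise cut it into $O(\eps/V)$ slabs of thickness $V=T^{-0.9}$ in the last coordinate. Mollifying at scale $T^{-5}$, we minorize each piece by a function $f$ of type (a) or (b), losing volume $O(T^{-5})$.

A point of $g_{s,t}y(\om,\eta)\cap\cR_\eps$ with $(s,t)\in\Delta_n$ gives an integer counted by $\cN$. This integer determines both the cell and the point. Summing Corollary \ref{triangle} over the pieces gives $\cN\ge(|\cR_\eps|-O(\rho\eps))\,n^2/2$. It remains to rescale $\rho$.
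\end{proof}

For the upper bound we need uniform integrability. Let $P_{s,t}(\om)$ be the maximum over $\eta$ of the number of points of $g_{s,t}y(\om,\eta)$ in $[-5,5]^3$.

\begin{lemma}\label{moment}
For almost every $\om$ and all large $T$, $\sum_{0\le s,t\le T}P_{s,t}^{5/4}\ll T^2$.
\end{lemma}

\begin{proof}
Let $\lambda_1,\lambda_2,\lambda_3$ be the successive minima of $g_{s,t}x(\om)$, and $\lambda^*$ the first minimum of its dual. We have $\lambda_1\lambda_2\lambda_3\asymp1$ and $\lambda_3\lambda^*\asymp1$ \cite[Ch.~VIII]{Ca}. Hence
$$P_{s,t}\ll\prod_i\max(1,1/\lambda_i)\ll1+(\lambda^*)^{-2}.$$
For dyadic $z<1$, let $X_z$ be the number of cells with $\lambda^*\le z$. We must bound $\sum_zz^{-5/2}X_z$. On $\Om_T$ only $z\ge T^{-3/2}$ occurs. By \eqref{dual}, the expected number of pairs of a cell and a nonzero dual vector of length at most $z$ is $O(z^3T^2+z^2T)$. So the terms with $z\le T^{-1/10}$ have expectation $O(T^{1.95})$, and Markov's inequality disposes of them.

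Let $z>T^{-1/10}$. For each primitive $h'\in\bZ^2$ up to sign, let $Y_{h'}$ count the cells having such a dual vector with $h\in\bZ h'$. These variables are functions of $h'\cdot\om$, hence pairwise independent. On $\Om_T$, \eqref{D} forces $T^{-3}2^s\le\bar h_1\le2^s$ and $T^{-3}2^t\le\bar h_2\le2^t$. So the cells counted by $Y_{h'}$ lie within $O(\log T)$ of a line, and we may truncate $Y_{h'}$ at $O(T\log T)$.

By Chebyshev's inequality, $X_z\le\sum Y_{h'}\ll z^3T^2$ on $\Om_T$ outside a set of measure $O(T^{-1/2})$. Sum over $z$ and apply the Borel--Cantelli lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{asymptotic}]
The lower bound is contained in Theorem \ref{main}. For the upper bound we may take $\eps$ rational, by monotonicity.

Consider a solution in $(2^{k-1},2^k]$. If the second coordinate of its grid point exceeds $2^{-k-1}$ in size, then $g_{s,t}$ maps the point into $\cR_\eps$ for some cell with $s+t=k$. Otherwise $g_{k,0}$ maps it into $[-1,1]^3$. Only $O(T^{3/2})$ of the cells involved lie outside $\Delta_n$. By Lemma \ref{moment} and H\"older's inequality they contribute $o(T^2)$.

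Fix $\sigma>0$ and a smooth $f$ with $1_{\cR_\eps}\le f\le1$ and $\int f\le|\cR_\eps|+\sigma$, supported as in case (c). For large $M$, apply Corollary \ref{triangle} to the observable $\max(1-F/M,0)$. This gives
$$\sum_{\Delta_n}\min(F_{s,t},M)\le\Bigl(\int f+O(\rho M)\Bigr)\frac{n^2}2 .$$
By Lemma \ref{moment}, removing the truncation adds $O(M^{-1/4}T^2)$. All these bounds are uniform in $\eta$. Let $\rho\to0$, then $M\to\infty$ and $\sigma\to0$.
\end{proof}

\section{Shifts with too few solutions}\label{few}

\begin{proof}[Proof of Theorem \ref{sharp}]
Take $N=2^T$ and $\eps=K/\log N$. Fix a dyadic square $D$. We construct a probability measure $Q$ on pairs $(\om,\eta)$, with $\om$ uniform on $D$, such that for large $T$
\begin{equation}\label{goal}
\bE_Q(1_{\Om_T}\cN)\le2K\log N-cT,
\end{equation}
where $c>0$ depends only on $K$. This suffices. Indeed, if the conclusion fails on a set of positive measure, choose $D$ in which that set has density greater than $1-\rho$. For large $T$ the left side of \eqref{goal} is then at least $(1-\rho)^2\,2K\log N$, which is impossible for small $\rho$.

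In this proof $L=6\lceil A'\log_2T\rceil$, with $A'$ a large absolute constant. Let $\cF_{i,j}$ be generated by $\be$, $\del$, the first $iL$ digits of $\al$ and the first $jL$ digits of $\ga$. Say that a box has \emph{type} $(s,t)$, where $s,t\le2T$, if its sides are within a factor $T^{20}$ of $2^{s+t},2^{-s},2^{-t}$.

Let $B$ have type $(s,t)$, and fix an atom of $\cF_{i,j}$ with $2s+t-iL\ge L/3$ and $s-jL\ge L/3$. Let $0\le\psi_1(\al),\psi_2(\ga)\le T$, with $\psi_1$ supported on intervals of level $2s+t$ that meet $\Om_T$ for the given $\be$. If $s\ge T/5$, then for the uniform measure on the atom
\begin{equation}\label{flat}
\bE(\psi_1\psi_2N_B)=(1+O(1/T))\,|B|\,\bE\psi_1\,\bE\psi_2+O(T^{-100}).
\end{equation}
To see this, split the atom into rectangles of levels $(2s+t-L/3,\,s-L/3)$. On each apply Lemma \ref{fourier} with $M=T$, and Lemma \ref{sieve} with $W=L/3$ and $Z=T^{21}$.

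\smallskip\noindent\textbf{The measure.}
Call $(i,j)$ \emph{active} if $(2s+t,s)=(iL-L/2,\ jL-L/2)$ for a cell $(s,t)\in[T/4,T/3]^2$. There are $\asymp T^2/L^2$ active pairs. Put $\vartheta=\min(K,1)$ and $r=\lfloor\frac1{200}\log_2T\rfloor$. The \emph{patch} of an active pair is the union of the boxes
$$g_{s-i',t-j'}^{-1}\bigl((\tfrac12,1]^2\times[0,\vartheta/T]\bigr),\qquad0\le i',j'<r .$$
The patches are disjoint, and each has volume $p=\vartheta r^2/4T$. Every grid point in a patch is a solution.

The density of $Q$ with respect to the uniform measure will be $\prod\varrho_{ij}$. Each factor is $\cF_{i,j}$-measurable with $0\le\varrho_{ij}\le1+16p$, and $\varrho_{ij}=1$ unless $(i,j)$ is active. We define the factors by induction on $i+j$. On an atom of $\cF_{i-1,j-1}$, the products $\prod_{j'<j}\varrho_{ij'}$ and $\prod_{i'<i}\varrho_{i'j}$ are the densities of probability measures $\mu$ for $\al$ and $\nu$ for $\ga$. Put $\pi=\mu\times\nu$.

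Let $H$ be the union of the atoms of $\cF_{i,j}$ which meet $\Om_T$ and on which the patch always contains a grid point. Obtain $H'$ from $H$ by deleting all sections $H_\al$ with $\nu(H_\al)>2p$ and all sections $H^\ga$ with $\mu(H^\ga)>2p$. If $\pi(H')\ge p/4$, put
$$\varrho_{ij}=1-1_{H'}+\frac{\nu(H'_\al)\,\mu(H'^\ga)}{\pi(H')},$$
and otherwise put $\varrho_{ij}=1$.

This factor has integral $1$ in each variable separately, with respect to $\mu$ and $\nu$. So the induction continues, and the density of $Q$ on $\cF_{i,j}$ is the product of the factors with indices at most $(i,j)$. In particular $\om$ is uniform on $D$. The factors in any three rows, or any three columns, have product at most $(1+16p)^{4T/L}\le T$.

\smallskip\noindent\textbf{Claim 1.} \emph{Let $B$ have type $(s,t)$, and let its first side be a half-open interval with integer endpoints. Then $\bE_Q(1_{\Om_T}N_B)\le(1+o(1))|B|+O(T^{-100})$.}

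Choose $i,j$ with $iL-2s-t$ and $jL-s$ in $[L,2L)$. Replace $1_{\Om_T}N_B$ by its maximum on each atom of $\cF_{i,j}$. The result is at most $N_{B^+}$, where $B^+$ is $B$ with its last two sides enlarged by a factor $1+1/T$. If $s<T/5$, then $Q$ is uniform on $\cF_{i,j}$ and the claim is clear. Otherwise, given $\cF_{i-3,j-3}$, the density of $Q$ on $\cF_{i,j}$ is at most $(1+16p)^9\psi_1(\al)\psi_2(\ga)$, with probability densities $\psi_1,\psi_2\le T$. Now apply \eqref{flat}.

\smallskip\noindent\textbf{Claim 2.} \emph{Each patch contributes at most $(3/4+o(1))p$ to $\bE_Q(1_{\Om_T}\cN)$.}

Let $N^+$ be the maximal number of grid points in the patch on each atom of $\cF_{i,j}$ that meets $\Om_T$, and $N^+=0$ elsewhere. Apply \eqref{flat} to slightly enlarged boxes. For every product set $E$ this gives
$$\pi(1_EN^+)\le(1+o(1))\,p\,\pi(E)+O(T^{-99}).$$
Since $1_H\le N^+$, taking for $E$ the union of the deleted rows, and then of the deleted columns, shows that $\pi(H\setminus H')=O(T^{-99})$.

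Outside a set of $\om$ of measure $o(1)$, we have $\om\in\Om_T$ and $g_{s,t}x(\om)\cap\cB=\{0\}$. For such $\om$ the patch contains at most one grid point. The average of $\mu$ is uniform on $D$, so with probability $1-o(1)$ these $\om$ have $\mu$-measure at least $1/2$. In that case \eqref{flat}, applied to slightly shrunken boxes, gives $\pi(H)\ge p/3$. Then $\pi(H')\ge p/4$, and
$$\pi(\varrho_{ij}N^+)\le(1+16p)\pi(N^+)-\pi(H')\le(3/4+o(1))p .$$
In the remaining case $\pi(\varrho_{ij}N^+)\le2p$. The claim follows.

\smallskip
Finally, we cover the part of
$$\{v:\ 1\le v_0\le N,\ |v_1|,|v_2|\le\tfrac12,\ |v_0v_1v_2|\le\eps\}$$
with integer $v_0$ that lies outside the patches. In the range $2^{k-1}<v_0\le2^k$, use one box for $|v_1|\le2^{-k}T^{-2}$. Elsewhere cut the dyadic ranges of $v_0$ and $v_1$ into $T$ equal parts, or into single integers if the range of $v_0$ is shorter. Over each part use at most two boxes, enlarged if necessary so that the last side is at least $T^{-5}/|v_0v_1|$.

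This gives $O(T^4)$ boxes as in Claim 1. Their total volume is at most $2K\log N+o(T)$ minus the volume of the patches, and the latter is $\asymp\vartheta T$. Claims 1 and 2 now give \eqref{goal}.
\end{proof}

\end{document}
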